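\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmain}{Main Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\Zc{\mathcal{Z}}
\def\0{\varnothing}
\def\sm{\setminus}
\def\eps{\varepsilon}
\def\ol{\overline}
\def\si{\sigma} \def\ta{\theta} \def\la{\lambda} \def\ga{\gamma}
\def\om{\omega} \def\vp{\varphi} \def\De{\Delta}
\def\le{\leqslant} \def\ge{\geqslant}
\def\uc{\mathbb{S}^1}
\def\disk{\mathbb{D}}
\def\cdisk{\overline{\mathbb{D}}}
\def\thu{\mathrm{Th}}
\def\bd{\mathrm{Bd}}
\def\diam{\mathrm{diam}}
\def\re{\mathrm{Re}\,}

\begin{document}

\title[Cutpoints of arbitrary subcontinua of Julia sets]
{Cutpoints of arbitrary subcontinua of polynomial Julia sets}
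\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every Cremer or Siegel fixed point of a complex polynomial has a
mother hedgehog, by a reduction to the case settled by Dudko--Lyubich and
Dudko--Luo--Zhang. For a connected polynomial Julia set $J$ this implies that
all rational impressions are points. We then determine how a repelling or
parabolic (pre)periodic point $x$ can cut an arbitrary, not necessarily
invariant, continuum $Q\subset J$, and we describe all Riemann rays to $Q$
that land at $x$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

It is an old problem to decide how wild a connected polynomial Julia set can be.
If there are no Cremer or Siegel cycles, then all rational impressions are points
\cite{kiw04,bfmot13}. In the presence of such cycles, results of this kind
have been available in special cases (see, e.g., \cite{pet96,bbco10,yan20}).
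To our knowledge, it has not even been excluded that the Julia set is an
indecomposable continuum \cite{mr93,iprx26}, or a \emph{red dwarf}, in which
every impression contains a Cremer point \cite{bo09,bbco10}. Blokh, Oversteegen
and Timorin \cite{bot20} found a property that needs no assumptions on cycles:
a repelling or parabolic periodic point can cut an \emph{invariant} subcontinuum
of the Julia set only in the way prescribed by external rays. (For small Julia
sets of renormalizations, Levin \cite{lev20} matches all rays.) In this paper
we drop the invariance.

\subsection*{Standing notation throughout the paper}
The symbols $\disk$ and $\uc$ stand for the open unit disk and the unit circle,
and $\ol E$, $\bd(E)$ for the closure and the boundary of $E\subset\C$.
Let $P$ be a polynomial of degree at least two whose filled Julia set $K$ and
Julia set $J$ are connected. The \emph{topological hull} $\thu(Q)$ of a compact
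set $Q$ is the union of $Q$ and its bounded complementary domains; $Q$ is
\emph{full} if $Q=\thu(Q)$ and \emph{invariant} if $P(Q)\subset Q$. For a
non-degenerate continuum $Q$, the external rays of $\thu(Q)$ are called
\emph{$Q$-rays}. Two simple curves that go from infinity to $x\in Q$ outside
$\thu(Q)$ are \emph{isotopic rel.~$Q$} if they define the same access, i.e., if
the Riemann map takes them to curves landing at the same point of $\uc$.
As in \cite{bot20}, repelling and parabolic periodic points are called
\emph{regular}; they and their iterated preimages are \emph{regular (pre)periodic}
points. The $K$-rays landing at such a point $x$, together with $x$, cut the
plane into open \emph{wedges}. All Fatou components below are bounded.

The theorem of \cite{bot20} concerns a regular periodic cutpoint $x$ of an
invariant continuum $Q\subset J$. It says that $Q$ meets each wedge at $x$ in a
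connected set, and that all $Q$-rays to $x$ are isotopic to $K$-rays.
Without invariance there is an obvious exception: for $P(z)=z^2$, the point $1$
cuts a short arc of $\uc$ around it. We show that there are no other exceptions.
Call a wedge $W$ at $x$ \emph{exceptional for $Q$} if it contains a Fatou
component $U$ such that $Q\cap\bd(U)$ is an arc with $x$ as a non-endpoint.

\begin{thmain}
Let $x$ be a regular (pre)periodic point with wedges $W_1,\dots,W_m$, and let
$s$ be the number of Fatou components with $x$ on the boundary.
Let $Q\subset J$ be any non-degenerate continuum containing $x$.
\begin{enumerate}
\item The set $Q\cap W_i$ is connected (possibly empty) unless $W_i$ is
exceptional, in which case it has exactly two components.
\item A $Q$-ray landing at $x$ is isotopic rel.~$Q$ to a $K$-ray landing at $x$,
or else it approaches $x$ inside the Fatou component $U$ of an exceptional wedge.
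\item The set $Q\sm\{x\}$ has at most $m+s$ components, and $s\le m$. For all
$P$ and $x$, the bound $m+s$ is attained by some $Q$.
\item If $x$ is periodic and $Q$ is invariant, then no wedge is exceptional.
\end{enumerate}
\end{thmain}

By (4), this contains the theorem of \cite{bot20}. The Main Theorem comes from
a separation property of $x$ (Theorem \ref{t:fiber}), which also gives the
following.

\begin{thma}
A regular (pre)periodic point $x$ has arbitrarily small connected (not
necessarily open) neighborhoods in $K$ and in $J$. The impression of a $K$-ray
contains $x$ only if the ray lands at $x$, and then this impression is $\{x\}$.
\end{thma}

Hence red dwarfs do not exist. Also, $J$ has a proper subcontinuum with interior
in $J$, so no polynomial Julia set is an indecomposable continuum.
Cremer and Siegel points are handled by the next theorem.

\begin{thmb}
Every Cremer or Siegel fixed point $a$ of $P$ lies in a full continuum $M$ such
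that $P:M\to M$ is a homeomorphism, $\bd(M)\subset J$, and $\bd(M)$ contains a
critical point. The only periodic point in $M$ is $a$.
\end{thmb}

In particular, boundaries of polynomial Siegel disks contain no periodic points.
The set $M$ is called a \emph{mother hedgehog}; the notion goes back to
P\'erez-Marco \cite{per97} and Childers \cite{chi08}. Its existence was proved
by Dudko and Lyubich \cite{dl22} in degree two, and by Dudko, Luo and Zhang
\cite{dlz26} for limits of polynomials with all critical points on the boundary
of a bounded type Siegel disk. Theorem B gives the existence part of
Conjecture II of \cite{dlz26}; we do not address uniqueness. Our proof depends
on the preprints \cite{dl22,dlz26} through Theorem \ref{t:pseudo}, which is not
needed if $P$ has no Cremer or Siegel cycles. Disconnected Julia sets are
discussed in Remark \ref{r:disc}.

\section{Mother hedgehogs of arbitrary polynomials}\label{s:mh}

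\subsection{Background from complex dynamics and continuum theory}
Standard facts of complex dynamics can be found in \cite{mil06}.

\begin{thm}[{\cite[Section 18]{mil06}, \cite[Section 6.1]{mcm94}}]\label{t:rays}
The landing points of rational $K$-rays are exactly the regular (pre)periodic
points. Finitely many $K$-rays land at such a point $x$; they are rational, and
periodic if $x$ is. Each wedge at $x$ meets $K$ in a non-empty connected set.
\end{thm}

A fixed point is \emph{rotational} if no invariant $K$-ray lands at it.
A \emph{rotational object} is a rotational fixed point or an invariant
parabolic domain.

\begin{thm}[\cite{gm93}]\label{t:gm}
The invariant $K$-rays and their landing points cut the plane into domains
containing one rotational object each.
\end{thm}

The next theorem is a form of the fixed point results of \cite{bfmot13,bot20}.

\begin{thm}[{\cite[Theorem 3.13]{bost21}}]\label{t:fxpt}
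If $X\subset J$ is a non-degenerate invariant continuum, then $\thu(X)$
contains a rotational object.
\end{thm}

\begin{thm}[\cite{ry08}]\label{t:ry}
A Fatou component $U$ that never maps to a Siegel disk is a Jordan domain.
\end{thm}

If such a $U$ is periodic, then the return map on $\bd(U)$ is conjugate to
$z\mapsto z^k$ on $\uc$ with $k\ge2$. Hence regular (pre)periodic points are
dense in $\bd(U)$ for every $U$ as in Theorem \ref{t:ry}. Given two of them, $a$
and $a'$, join them by a crosscut of $U$ and add one $K$-ray landing at each.
Call the resulting curve a \emph{cut through $U$}. It meets $J$ only at $a,a'$
and separates the two arcs of $\bd(U)\sm\{a,a'\}$.

\begin{thm}[Boundary bumping, {\cite[Chapter V]{nad92}}]\label{t:bb}
Let $Q$ be a continuum. Every component of a proper closed subset $A$ of $Q$
meets the boundary of $A$ in $Q$. If $E$ is a component of $Q\sm\{x\}$, where
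$x\in Q$, then $E\cup\{x\}$ is a continuum.
\end{thm}

\begin{thm}[Borsuk, Eilenberg; see \cite{kur68}]\label{t:be}
Let $Z\subset\C$ be compact. Every continuous map $Z\to\C\sm\{0\}$ is homotopic
to a finite product $\prod(z-a_j)^{n_j}$, where the points $a_j$ lie in distinct
bounded components of $\C\sm Z$. A rational function without zeros or poles on
$Z$ is null-homotopic on $Z$ only if it has equally many zeros and poles in each
bounded component of $\C\sm Z$.
\end{thm}

\subsection{An overview of some theorems on Siegel disks}

\begin{thm}[Shishikura, Zhang \cite{zha11}]\label{t:qdisk}
An invariant Siegel disk of a degree $d$ polynomial with rotation number $\ta$ of
bounded type is a quasidisk, with a constant depending only on $d$ and $\ta$.
Its boundary contains a critical point.
\end{thm}

Suppose that this disk $\De$ is centered at $0$. As in \cite{dlz26}, call the
polynomial \emph{Zakeri} if all its critical points lie in $\bd(\De)$. A number is
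\emph{eventually golden} if all but finitely many entries of its continued
fraction equal $1$. Such numbers are dense.

\begin{thm}[\cite{dl22} for $d=2$; {\cite[Section 1.4, Theorem A]{dlz26}}]
\label{t:pseudo}
Let $f_n$ be monic Zakeri polynomials of degree $d$ whose Siegel disks $\De_n$
have eventually golden rotation numbers.
\begin{enumerate}
\item There are closed quasidisks $Z_n\supset\ol\De_n$, with a constant depending
only on $d$, such that $f_n$ is one-to-one on $Z_n$.
\item If $f_n\to f$, the rotation number of $f$ at $0$ is irrational, and
$\ol\De_n\to H$ in the Hausdorff metric, then $f$ is one-to-one on $H$.
\end{enumerate}
\end{thm}

\subsection{A maximum principle}
Fix $d\ge2$ and a number $\ta$ of bounded type, and set $\la=e^{2\pi i\ta}$. For
$b\in\C^{d-1}$, let
\[
f_b(z)=\la\int_0^z(1-b_1t)\cdots(1-b_{d-1}t)\,dt .
\]
The critical points of $f_b$ are the finite ones among the points $c_i=1/b_i$.
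Let $\De_b$ be the Siegel disk of $f_b$ at $0$, let $r(b)$ be its conformal
radius, and let $h_b:\{|u|<r(b)\}\to\De_b$ be the linearizing map with
$h_b'(0)=1$. Here $\De_0=\C$ and $r(0)=\infty$. Since $f_{tb}(z)=f_b(tz)/t$, we
have $\De_{tb}=\De_b/t$ and $r(tb)=r(b)/|t|$.

\begin{lem}\label{l:cont}
The radius $r(b)$ and the curve $\bd(\De_b)$ depend continuously on $b\ne0$.
\end{lem}

\begin{proof}
Let $b^n\to b\ne0$. The numbers $r(b^n)$ are bounded above by the Koebe
$\frac14$-theorem. They are bounded away from $0$, since the estimate in Siegel's
theorem is uniform on compact families. By Theorem \ref{t:qdisk}, the maps
$u\mapsto h_{b^n}(r(b^n)u)$ extend from $\disk$ to uniformly quasiconformal
homeomorphisms of the sphere. Thus every subsequence has a further subsequence
converging uniformly to a homeomorphism $\psi$. On $\disk$, the map $\psi$ is
conformal and conjugates the rotation to $f_b$. Hence $\psi(\disk)$ is an
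invariant subdisk of $\De_b$. Its boundary contains a limit of critical points of
the maps $f_{b^n}$, which is a critical point of $f_b$. Therefore
$\psi(\disk)=\De_b$.
\end{proof}

It follows that $\Omega=\{b: r(b)\ge1\}$ is closed and that points with $r(b)>1$
are interior to it. By the Koebe theorem, $|b_i|\le4$ on $\Omega$, so $\Omega$ is
compact. The Taylor coefficients of $h_b$ are polynomials in $b$ and obey the
usual bounds for univalent maps. Hence $h_b(u)$ is holomorphic in $(b,u)$ on the
open set $|u|<r(b)$. Set
\[
\Zc=\{b: r(b)=1 \text{ and } c_1,\dots,c_{d-1}\in\bd(\De_b)\}.
\]
For $b\in\Zc$, the map $f_b$ is a Zakeri polynomial of degree exactly $d$.

Reductions to Zakeri polynomials by a maximum principle are due to Zhang
\cite{zha12} and to Buff, Ch\'eritat and Roesch \cite{bcr26}. The main theorem
of \cite{bcr26} is the case $F(b)=|b_1\cdots b_{d-1}|$ of the following.

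\begin{thm}\label{t:max}
If $F$ is continuous and plurisubharmonic near $\Omega$, then
$\max_\Omega F=\sup_\Zc F$.
\end{thm}

\begin{proof}
Suppose not. Then, for a small $\eps>0$, the maximum of $F+\eps\|b\|^2$ on
$\Omega$ is attained at some $b^0\notin\Zc$. Add the pluriharmonic function
$\eps\|b\|^2-\eps\|b-b^0\|^2$ to $F$. Now $b^0$ is the only point of maximum of
$F$ on $\Omega$. It cannot be an interior point, so $r(b^0)=1$. We may assume that
$c_i\in\bd(\De_{b^0})$ exactly for $i\le k$, where $1\le k\le d-2$.

Let $N$ be a small open ball centered at $b^0$ in the hyperplane $b_1=b^0_1$.
By Lemma \ref{l:cont}, for $b\in N$ only $c_1,\dots,c_k$ can lie in $\bd(\De_b)$,
and these points are finite and not fixed. Call indices $i,j\le k$
\emph{equivalent at $b$} if the $f_b$-orbits of $c_i$ and $c_j$ intersect. Let $e$
be the least number of equivalence classes that occurs in $N$. As $N$ shrinks, $e$
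does not decrease, so it stabilizes. Thus we may assume that there are points
$b'$ with $e$ classes arbitrarily close to $b^0$.

Take such a $b'$. The equivalence at $b'$ is generated by $k-e\le d-3$ equations
of the form $f_b^n(c_i)=f_b^l(c_j)$. Since $\dim N=d-2$, these equations hold on
an irreducible closed analytic curve in $N$ through $b'$. Let $A$ be its
normalization. This is a connected Riemann surface mapped properly to $N$, and we
denote its points and their images in the same way. By the minimality of $e$, the
equivalence relation is the same at all points of $A$.

We claim that, for each $i\le k$, the functions $b\mapsto f_b^n(c_i)$ form a
normal family on $A$. If $e=1$, then all $k$ orbits are bounded, since one of them
lies in $\bd(\De_b)$; the bound is locally uniform wherever the degree of $f_b$
is locally constant. The degree drops only on a discrete subset of $A$, and the
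maximum principle extends the bound over this subset. If $e>1$, choose $j$ not
equivalent to $i$. Then our functions omit the distinct values $c_j$ and
$f_b(c_j)$, and Montel's theorem applies.

The closed sets $\{b\in A:c_i\in\bd(\De_b)\}$, $i\le k$, cover $A$. Fix $i$ for
which this set contains a non-empty open set $O$. The functions $f_b^n(c_i)$ are
bounded at points of $O$, hence locally uniformly bounded on $A$. If $\la^{n_j}$
converges, then $f_b^{n_j}(c_i)$ converges on $O$, and so on $A$ by Vitali's
theorem. Thus there are continuous maps $\psi_b:\uc\to\C$, holomorphic in
$b\in A$, with $\psi_b(\la^n)=f_b^n(c_i)$. For $b\in O$, the map $\psi_b$ is the
boundary value of a Riemann map $(\disk,0)\to(\De_b,0)$. So its Fourier
coefficients of non-positive index vanish on $O$, and therefore on $A$.

Hence every $\psi_b$ extends to a non-constant holomorphic map of $\disk$ with
$\psi_b(0)=0$ and $f_b(\psi_b(u))=\psi_b(\la u)$. The bounded invariant domain
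$\psi_b(\disk)$ lies in $\De_b$. The map $h_b^{-1}\circ\psi_b$ commutes with an
irrational rotation, so it is the multiplication by $\rho(b)=\psi_b'(0)$. Since
$\psi_b(1)=c_i\notin\De_b$, we get $|\rho(b)|=r(b)$.

Choose $\tau\in\uc$ with $\tau\rho(b')=r(b')$. Then $b\mapsto\tau\rho(b)b$ is a
holomorphic map from $A$ to $\Omega$. As $b$ leaves compact subsets of $A$, its
image approaches the compact set
$\Omega'=\{tb: b\in\ol N\sm N,\ |t|=r(b)\}\subset\Omega\sm\{b^0\}$. By the maximum
principle, $F(r(b')b')\le\max_{\Omega'}F<F(b^0)$. Letting $b'\to b^0$, we get a
contradiction.
\end{proof}

\subsection{New mother hedgehogs}
The polynomial
\[
q_b(z,w)=\frac{f_b(z)-f_b(w)}{\la(z-w)}
\]
does not depend on $\la$ and has no zeros in $\De_b\times\De_b$. Let $\ell_b$ be
its logarithm there, normalized by $\ell_b(0,0)=0$. Both $\ell_b(z,w)$ and
$\|b\|\,|z-w|$ are invariant under the rescaling $(b,z,w)\mapsto(tb,z/t,w/t)$.
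Now fix eventually golden numbers $\ta_n$ converging to an arbitrary
irrational number $\ta$.

\begin{lem}\label{l:zak}
There is a constant $L_0$, and for each $\eps>0$ a constant $L$, with the
following property. If $f_b$ is a Zakeri polynomial of degree $d$ with rotation
number $\ta_n$ and $z,w\in\De_b$, then $\|b\|\,|z-w|\le L_0$ and
$\re\ell_b(z,w)\le L_0$. If, moreover, $n\ge L$ and $\|b\|\,|z-w|\ge\eps$, then
$|\ell_b(z,w)|\le L$.
\end{lem}

\begin{proof}
Rescale so that $f_b$ is monic. Its filled Julia set is connected, has capacity
$1$ and contains $0$, so it lies in the disk $|z|\le4$. Also,
$|c_1\cdots c_{d-1}|=1/d$. Hence all $|b_i|$ are bounded away from $0$ and
$\infty$, which gives $L_0$.

If $L$ does not exist, then along a subsequence we have monic Zakeri polynomials
$f_n\to f$ and points $z_n\to z$, $w_n\to w\ne z$ in their Siegel disks $\De_n$
such that $\ell_n(z_n,w_n)\to\infty$. Here $q_n\to q$ and $\ell_n$ denote the
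corresponding functions. We may assume that the sets $\ol\De_n$ converge. By
Theorem \ref{t:pseudo}(2), $q(z,w)\ne0$.

The quasidisk $Z_n$ contains $0$ and has a critical point on its boundary. So the
spherical diameter of $\bd(Z_n)$ is bounded below. Passing to a subsequence, write
$Z_n=\chi_n(\cdisk)$, where the quasiconformal maps $\chi_n$ converge uniformly
to a homeomorphism $\chi$ of the sphere. Then $\chi(\disk)\subset\C$, and $f$ is
univalent on $\chi(\disk)$ by Hurwitz's theorem. The function $\ell_n$ extends to
a logarithm of $q_n$ on $\chi_n(\disk)\times\chi_n(\disk)$. The paths
\[
t\mapsto\bigl(\chi_n(t\chi_n^{-1}(z_n)),\ \chi_n(t\chi_n^{-1}(w_n))\bigr),
\qquad 0\le t\le1,
\]
converge uniformly to a path in $\C^2$ on which $q\ne0$. Hence the increments of
$\ell_n$ along them are bounded. The same holds with $(0,0)$ in place of
$(z_n,w_n)$, because $q(0,0)=1$. The two paths start at the same point, so
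$\ell_n(z_n,w_n)$ is bounded, a contradiction.
\end{proof}

Let $f$ be a polynomial of degree $d$ with connected Julia set, such that
$f(0)=0$ and $f'(0)=e^{2\pi i\ta}$. Until the end of Section \ref{s:legs}, the
symbols $K$ and $J$ refer to $f$. The polynomials $f_n=e^{2\pi i(\ta_n-\ta)}f$
have the form $f_b$, with rotation numbers $\ta_n$ and the same $b\ne0$. Their
Siegel disks $\De_n$ are uniformly bounded. Passing to a subsequence, assume that
$\ol\De_n\to M$ in the Hausdorff metric. Then $M$ is a continuum, $f(M)=M$, and $M$
contains $0$ and a critical point. Clearly, $M\subset K$. Since attracting basins
persist under perturbation, $M$ misses all attracting basins. In particular,
\emph{no critical point in $M$ is periodic}.

\begin{prop}\label{p:inj}
The map $f$ is one-to-one on $M$.
\end{prop}

\begin{proof}
Fix $\eps>0$, and set $\Psi(\ell)=(L_0-\ell)/(L_0-\ell+1)$. Then $|\Psi|<1$ on
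the half-plane $\re\ell\le L_0$, and $\Psi(\ell)\to1$ as $\ell\to\infty$. Choose
an integer $j$ such that $L_0|\Psi(\ell)|^j\le\eps$ whenever $\re\ell\le L_0$ and
$|\ell|\le L$. Consider the family $f_b$ with rotation number $\ta_n$, $n\ge L$.
By Lemma \ref{l:zak}, the inequalities
\begin{equation}\label{e:peak}
\re\ell_b(z,w)\le L_0,\qquad \|b\|\,|z-w|\,|\Psi(\ell_b(z,w))|^j\le\eps
\end{equation}
hold for $b\in\Zc$ and $z,w\in\De_b$. Substitute $z=h_b(u)$ and $w=h_b(u')$ with
fixed $u,u'\in\disk$. By Theorem \ref{t:max}, the first inequality holds on
$\Omega$. Then the left side of the second one is continuous and plurisubharmonic
near $\Omega$, so the second inequality holds on $\Omega$ too. By rescaling,
\eqref{e:peak} holds for all $b\ne0$ and all $z,w\in\De_b$.

Suppose that $f(z)=f(w)$ for distinct $z,w\in M$, and let $b$ be the parameter
of $f$. Choose $z_n,w_n\in\De_n$ converging to $z,w$. Then $q_b(z_n,w_n)\to0$,
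so the corresponding values of $\Psi$ tend to $1$. As $j$ is independent of $n$,
we get $\|b\|\,|z-w|\le\eps$. This is false for small $\eps$.
\end{proof}

Let $M^*$ be the set of all $w$ such that the polynomial $(f(z)-f(w))/(z-w)$
vanishes at $(z,w)$ for some $z\in M$. Then $M^*$ is compact and
$f^{-1}(M)=M\cup M^*$. By Proposition \ref{p:inj}, the set $M\cap M^*$ consists of
the critical points in $M$. The next lemma expresses the fact that $M$ rotates.

\begin{lem}\label{l:rot}
There is an integer $k$ with the following property. Let $D$ be a closed round disk
centered at a point of $M$ and disjoint from $M^*$. Let $\eta\subset\C\sm M$ be a
path from a point $w\in D$ to $f(w)$. Then $M\subset\thu(S)$, where
$S=\bigcup_{j=0}^kf^j(D\cup\eta)$.
\end{lem}

\begin{proof}
Since $\ta_n\to\ta$ and $\ta$ is irrational, we can choose $k$ so that, for large
$n$, any $k$ consecutive points of an orbit in $\bd(\De_n)$ meet every open arc of
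$\bd(\De_n)$ that joins a point to its $f_n$-image.

Let $n$ be large. Then $f_n(D\sm\ol\De_n)$ misses $\ol\De_n$. Otherwise, for
infinitely many $n$, a point of $D$ and a different point of $\ol\De_n$ would have
the same image, and in the limit $D$ would meet $M^*$. Let $I_n\subset D$ be a
segment from $w$ that meets $\ol\De_n$ only at its other endpoint $z_n$. Then
\[
\eta_n=I_n\cup\eta\cup[f(w),f_n(w)]\cup f_n(I_n)
\]
is a path from $z_n$ to $f_n(z_n)$ that is otherwise disjoint from $\ol\De_n$. In
$\C\sm\De_n$, it separates from infinity one of the two open arcs of $\bd(\De_n)$
with these endpoints. Denote this arc by $A_n$.

Suppose that a path $\ga$ from infinity to a point of $M$ misses $S$. Extend $\ga$
by a short segment to reach $\ol\De_n$, and stop it at its first point $p_n$ in
$\ol\De_n$. The resulting paths $\ga_n$ stay at a definite distance from $S$. By
the choice of $k$, we have $p_n=f_n^j(p'_n)$ for some $p'_n\in A_n$ and $j<k$. A lift of
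$\ga_n$ under $f_n^j$ joins $p_n'$ to infinity outside $\De_n$, so it meets
$\eta_n$. Thus $\ga_n$ meets $f_n^j(\eta_n)$. But the sets $f_n^j(\eta_n)$, $j<k$,
lie in any given neighborhood of $S$ for large $n$, a contradiction.
\end{proof}

The proof applies equally to an iterate of $f$, with the same $M$ and with $M^*$
and $k$ defined for this iterate.

\begin{proof}[Proof of Theorem B]
We may assume that $a=0$ and $P=f$. Suppose that $y\in M$ is a regular periodic
point. Pass to an iterate that fixes $y$ and a $K$-ray $R$ landing at $y$. Apply
Lemma \ref{l:rot} to a small disk $D$ centered at $y$ and to an arc
$\eta\subset R$ close to $y$. Then $S$ lies in an arbitrarily small disk, which is
absurd. So $M$ contains no regular periodic points. It contains no attracting
ones either. By Theorem \ref{t:gm} applied to the iterates of $f$, the only
periodic point in $M$ is $0$.

Set $H=\thu(M)$. Then $f(H)\subset H\subset K$ and $H\cap J\subset M$. We claim
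that a Fatou component $U$ meeting $H$ lies in $M$.

First let $U$ be periodic. Passing to an iterate, assume that it is invariant. It
is not parabolic, as $M$ contains no parabolic point. If it is attracting, then it
misses $M$. If it is a Siegel disk, then $M\cap U$ is a union of invariant circles
(we count the center as one). Being connected and not contained in $U$, the set $M$
contains with each circle all the larger ones. So if $U\not\subset M$, then in
either case $U_0=U\sm M$ is an invariant domain in $H$ with $\bd(U_0)\subset M$.
Take a non-critical point $z\in\bd(U_0)$. Choose a path from infinity to
$\bd(H)\subset M$ that avoids the interior of $H$ and the points
$z,\dots,f^k(z)$. For a small disk $D$ centered at $z$ and a path
$\eta\subset U_0$ as in Lemma \ref{l:rot}, the set $S$ misses the chosen path, a
contradiction.

If a non-periodic $U$ meets $H$, we may assume that $f(U)$ is periodic. Then the
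cycle of $f(U)$ lies in $M$, so $U\cap M=\0$ by Proposition \ref{p:inj}. Hence
$U\subset H\cap M^*$, and $\bd(U)$ lies in the finite set $M\cap M^*$, which is
impossible.

The claim shows that $M=H$ and $\bd(M)\subset J$. By Proposition \ref{p:inj},
$f:M\to M$ is a homeomorphism, and a critical point in $M$ is not interior to $M$.
\end{proof}

\section{Continua from hedgehogs to periodic points}\label{s:legs}

We keep $f$ and $M$ from Section \ref{s:mh}. A point is \emph{precritical} if its
forward orbit contains a critical point, and \emph{postcritical} if it lies in the
forward orbit of a critical value. Our aim is the following.

\begin{prop}\label{p:leg}
Given a point $x$, there are a continuum $C\subset K$ and a repelling periodic
point $y\in C\sm\{x\}$ such that all points of $C\sm\{y\}$ are eventually mapped
to $M$, and $C\cap M$ is a non-empty set of precritical points.
\end{prop}

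The continuum $C$ is an analog of a bubble ray (cf.\ \cite{pet96,yan20}). Since
critical orbits outside $M$ may be dense in $J$, we do not try to land a prescribed
chain of pullbacks of $M$. Instead we find a suitable chain by ergodic theory, in
the spirit of the geometric coding trees of Przytycki and Zdunik \cite{pz94}.

\begin{lem}\label{l:seed}
There are an iterate $g$ of $f$, a full continuum $E$ without postcritical points,
and points $p\in E\cap M$ and $p_0\ne p_1$ in $E$ such that $g(p_0)=g(p_1)=p$.
Moreover, $g(E)\subset M$, and all points of $E\cap M$ are precritical.
\end{lem}

\begin{proof}
Let $c\in M$ be a critical point. Consider the zero set of $(f(z)-f(w))/(z-w)$ in
$M\times\C$. It is compact, and its projection to $M$ is open and at most
$(d-1)$-to-one. Hence each of its components projects onto $M$. Let $M'$ be the
projection of the component of $(c,c)$ to the second coordinate. Then
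$c\in M'\subset M^*$ and $f(M')=M$.

An orbit that visits $M'$ stays in $M$ afterwards, and $M\cap M'$ consists of
non-periodic critical points. So every orbit visits $M'$ finitely many times.
Choose $j$ such that no critical orbit visits $M'$ at a time $\ge j$, and every
critical orbit that enters $M$ does so by time $j$. Take $p\in M$ with
$f^j(p)=c$, and let $D$ be the component of $f^{-j}(M')$ containing $p$. Then $D$
has no postcritical points, and $f^l(D)=M$ for $l=j+1$.

Choose $z_0,z_1\in D$ with $f^l(z_0)=f^{l+1}(z_1)=p$. For $i=0,1$, let $D_i$ be
the component of $f^{-l-i}(D)$ containing $z_i$, and choose $p_i\in D_i$ with
$f^{l+i}(p_i)=z_{1-i}$. Then $g=f^{2l+1}$ takes $p_0$ and $p_1$ to $p$. If
$p_0=p_1$, then $z_0=f(z_1)$. In this case $f^j(z_0)=f^l(z_1)\in M'\cap M$ is
critical, and its image $p\in D$ is postcritical. Hence $p_0\ne p_1$.

Set $E_0=D\cup D_0\cup D_1$ and $E=\thu(E_0)$. Since $M$ is full, $g(E)\subset M$.
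The continuum $E_0$ has no postcritical points, and $E_0\cap f^{-j}(M)$ is a finite
set of precritical points. Let $O$ be a component of $E\sm E_0$. It lies in the
Fatou set. If $f^j(O)$ met $M$, then $f^j(\ol O)\subset M$, because
$\bd(M)\subset J$; so $\bd(O)$ would be finite. Thus
$E\cap f^{-j}(M)\subset E_0$. This proves the claim about $E\cap M$. Finally, by
the choice of $j$, a postcritical point in $E$ would lie in $f^{-j}(M)$, hence in
$E_0$.
\end{proof}

All branches of $g^{-n}$ are defined near $E$, and distinct branches have disjoint
images. To each word $v$ of length $n$ in the letters $0,1$, assign a branch
$\vp_v$ of $g^{-n}$ as follows: the empty word gets the identity, and
$\vp_{vi}(p)=\vp_v(p_i)$. Set $E_v=\vp_v(E)$. By induction, distinct words of the
same length get distinct branches, and
\[
E_v\cap E_{vi}\ne\0,\qquad g\circ\vp_{iv}=\vp_v .
\]
Let $\si$ be the shift on one-sided sequences $\om$ of zeros and ones. Write
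$\om|n$ for the initial word of $\om$ of length $n$.

In the next lemma, branches are counted as in \cite{lyu83}, and words are counted
by a known argument from symbolic dynamics (cf.\ \cite{mil12,pav22}).

\begin{lem}\label{l:shift}
There are a closed $\si$-invariant set $\Sigma$ of positive topological entropy
and an integer $n_1$ such that $\diam(E_{\om|n})\le2^{-n/4}$ for all
$\om\in\Sigma$ and $n\ge n_1$.
\end{lem}

\begin{proof}
Let $O\supset E$ be a bounded Jordan domain without critical values of $g^{n_0}$.
Call a word $v$ \emph{good} if $\vp_v$ extends holomorphically to $O$. All words of
length at most $n_0$ are good. For good words of a given length, the domains
$\vp_v(O)$ are pairwise disjoint, and they lie in a disk independent of the length.

Forbid each word $iv$ that is not good while $v$ is good. For such a word,
$\vp_v(O)$ contains a critical value of $g$. So this forbids at most $2\deg(g)$
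words of each length, and every word that is not good ends with a forbidden word.
By the Koebe theorem, $\diam(E_v)^2$ is at most a constant times the area of
$\vp_v(O)$ if $v$ is good. Hence at most $\mathrm{const}\cdot2^{n/2}$ good words of
length $n$ have $\diam(E_v)>2^{-n/4}$. Forbid these too if $n\ge n_1$.

Let $N_l$ be the number of forbidden words of length $l$. Since
$\frac23\sqrt2<1$, we can choose first $n_0$ and $O$, and then $n_1$, so that
$\sum_lN_l(2/3)^{l-1}\le1/2$. Call a word or a sequence \emph{admissible} if it has
no forbidden subwords. Let $a_n$ be the number of admissible words of length $n$.
Appending one letter at a time, we see that
\[
a_n\ge2a_{n-1}-\sum_{l\le n}N_l\,a_{n-l}.
\]
By induction, $a_n\ge\frac32a_{n-1}$.

Let $\Sigma$ be the set of admissible sequences. The bound on diameters holds by
construction. Let $a'_l$ be the number of words $\om|l$ with $\om\in\Sigma$. By
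compactness, for some $j=j(l)$ every admissible word of length $l+j$ begins with
one of these words. Therefore $a_{nl+j}\le2^j(a'_l)^n$ for all $n$, and
$a_l'\ge(3/2)^l$.
\end{proof}

We also need Ruelle's inequality and Pesin theory in the following form.

\begin{thm}[{\cite[Sections 11.1, 11.2]{pu10}}]\label{t:pesin}
Let $\nu$ be an ergodic $g$-invariant probability measure on $K$ of positive
entropy. For almost every backward orbit $(y_0,y_1,\dots)$ in the natural
extension, there is an open disk $O$ centered at $y_0$ on which all branches $G_n$
of $g^{-n}$ with $G_n(y_0)=y_n$ are defined, and $\diam(G_n(O))\to0$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{p:leg}]
By Lemma \ref{l:shift}, the connected sets $T_j(\om)=\bigcup_{i\ge j}E_{\om|i}$
converge to a point $\pi(\om)\in K$ as $j\to\infty$, uniformly in $\om\in\Sigma$.
The map $\pi$ is continuous, and $g\circ\pi=\pi\circ\si$. Take an ergodic measure
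$\mu$ of positive entropy on $\Sigma$, and set $\nu=\pi_*\mu$.

Let us show that $\nu$ has positive entropy. Atoms of $\nu$ are periodic. The sets
$E_v$ miss the attracting basins, and hence so does $\pi(\Sigma)$. Thus $\nu$ gives
no mass to critical points. Suppose that the entropy of $\nu$ is zero. Then $g$ is
one-to-one on a Borel set $A$ of full measure \cite[Chapter 4]{wal82}, and we may
assume that $A$ has no critical points. If $\pi(0\om)=\pi(1\om)$, then this point
is critical, being the limit of the distinct points $\vp_{0v}(p)$, $\vp_{1v}(p)$
with equal $g$-images, where $v=\om|n$. Hence $\si$ is one-to-one on
$\pi^{-1}(A)$. Then the first letter of a sequence is almost surely determined by
the others, and $\mu$ has zero entropy, a contradiction. In particular, $\nu$ has
no atoms.

Take a $\mu$-typical backward orbit $\om^0,\om^1,\dots$ of $\si$, and set
$y_n=\pi(\om^n)$. Let $O$ and $G_n$ be given by Theorem \ref{t:pesin}. As
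$y_0\ne x$, we may assume that $x\notin O$. Choose $j$ such that
$T_j(\om)\subset O$ for all $\om\in\Sigma$ with $\om|j=\om^0|j$. By Poincar\'e
recurrence, $\om^n\to\om^0$ along a subsequence. So there is $n>0$ with
$\om^n|j=\om^0|j$ and $\ol{G_n(O)}\subset O$. The iterates of $G_n$ converge on $O$
to a point $y\in O$, which is a repelling periodic point of $f$.

The connected set $T_{n+j}(\om^n)\cup\{y_n\}$ is mapped by $g^n$ into $O$, so it
lies in the component $G_n(O)$ of $g^{-n}(O)$. It follows that
$G_n(E_{\om^n|j})=G_n(E_{\om^0|j})=E_{\om^n|(n+j)}$. Thus the continuum
$C_0=\bigcup_{i=j}^{n+j}E_{\om^n|i}\subset O$ meets its $G_n$-image, and
\[
C=\bigcup_{i=0}^{j}E_{\om^0|i}\ \cup\ \bigcup_{i\ge0}G_n^i(C_0)\ \cup\ \{y\}
\]
is a continuum. It contains $p\in M$, and all its points except $y$ are eventually
mapped to $E$. Since $y\notin M$, Lemma \ref{l:seed} completes the proof.
\end{proof}

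\section{Arbitrary continua and their cutpoints}\label{s:cut}

We now return to $P$ and prove Theorem A and the Main Theorem.

\medskip

\noindent\textbf{More standing notation.}
In this section, $x$ is a regular (pre)periodic point of $P$, and $W$ is a wedge
at $x$.

\medskip

We use a version of Schleicher's fibers \cite{sch99} in which rays may be joined by
arbitrary continua.

\begin{dfn}\label{d:barrier}
A \emph{barrier for $x$} is a union $B$ of finitely many continua (possibly points)
in $K\sm\{x\}$ and finitely many $K$-rays landing in these continua. Let $V(B)$ be
the component of $\C\sm B$ containing $x$, and set $Y(B)=K\cap\ol{V(B)}$. The
\emph{fiber} $X(x)$ is the intersection of the sets $Y(B)$ over all barriers $B$.
\end{dfn}

\begin{lem}\label{l:fiber}
The sets $Y(B)$ and $X(x)$ are continua. Moreover, $X(x)\subset J$ and
$P(X(x))\subset X(P(x))$.
\end{lem}

\begin{proof}
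Let $G$ be the Green function of $K$. The set $V(B)\sm K$ is a union of $K$-rays.
Sliding along them retracts $V(B)$ onto $V(B)\cap\{G\le\eps\}$, so the latter set
is connected. As $\eps\to0$, the closures of these sets decrease to $Y(B)$. Hence
$Y(B)$ is a continuum. A union of two barriers is a barrier, so $X(x)$ is the
intersection of a directed family of continua.

A closed disk in a Fatou component is a barrier, which gives $X(x)\subset J$. If $B$
is a barrier for $P(x)$, then $P^{-1}(B)$ is a barrier for $x$, and $P$ maps
$V(P^{-1}(B))$ into $V(B)$. This gives the last claim.
\end{proof}

\begin{thm}\label{t:fiber}
The fiber $X(x)$ equals $\{x\}$.
\end{thm}

\begin{proof}
By Lemma \ref{l:fiber}, we may assume that $x$ is periodic. Let $f$ be an iterate
of $P$ that fixes $x$ and the $K$-rays landing at it. Then $X=X(x)$ is
$f$-invariant. For any barrier $B$, the inclusion
$X\subset\ol{V(B\cup f^{-1}(B))}$ shows the following.
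\begin{itemize}
\item[$(*)$] Arbitrarily close to any point of $X$ there are points $w$ such that
both $w$ and $f(w)$ lie in $V(B)$.
\end{itemize}
Suppose that $X$ is non-degenerate. By Theorem \ref{t:fxpt}, $\thu(X)$ contains a
rotational object of $f$. Note that $\thu(X)\cap J=X$, and that a Fatou component
meeting $\thu(X)$ has its boundary in $X$. There are three cases.

Suppose that the object is a regular fixed point $a$. Then $a\in X\sm\{x\}$. The
point $a$ and all $K$-rays landing at it form a barrier $B$, and $V(B)$ is a wedge
at $a$. Near $a$, the map $f$ permutes the wedges and fixes none of them. This
contradicts $(*)$.

Suppose that the object is an attracting point or a parabolic domain. Then
$\bd(U)\subset X$ for an attracting or parabolic domain $U$. A cut $B$ through $U$
that misses $x$ is a barrier. One of the two arcs of $\bd(U)\sm B$ is disjoint from
$\ol{V(B)}$, a contradiction.

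Finally, suppose that the object is a Cremer or Siegel point, and let $M$ be its
mother hedgehog from Section \ref{s:mh}. Then $X\cap M$ contains the Cremer point or
the boundary of the Siegel disk. The set $X\cap M$ is $f$-invariant and has no
periodic critical points, so it contains a point $z$ that is not precritical. Take
$C$ and $y$ from Proposition \ref{p:leg}, and let $\Lambda$ be the union of $C$ and
a $K$-ray landing at $y$. Since $x$ is fixed and $x\notin M$, both $M$ and $\Lambda$
are barriers. The orbit of $z$ misses $\Lambda$.

Let $k$ be as in Lemma \ref{l:rot}, and set
$B=M\cup\bigcup_{j=0}^kf^{-j}(\Lambda)$. Choose a closed disk $D$ centered at $z$
that misses $M^*$ and all $f^{-j}(\Lambda)$, $j\le k$. By $(*)$, some path
$\eta\subset V(B)$ joins a point $w\in D$ to $f(w)$. Then
$S=\bigcup_{j=0}^kf^j(D\cup\eta)$ misses $\Lambda$. But $\Lambda$ is connected,
unbounded, and meets $M$. So $M\not\subset\thu(S)$, contrary to Lemma \ref{l:rot}.
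\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem \ref{t:fiber} and compactness, the sets $Y(B)$ can be made arbitrarily
small. They are connected neighborhoods of $x$ in $K$. The rays of $B$ cut
$\C\sm K$ into finitely many open sectors $S$. As in Lemma \ref{l:fiber}, the sets
$\ol S\cap K$ are continua, and their union is $J$. Those containing $x$ lie in
$Y(B)$ and together form a connected neighborhood of $x$ in $J$.

If a $K$-ray $R$ lands at $x$, then $R$ and all rays with nearby arguments lie in
$V(B)$. So the impression of $R$ lies in every $Y(B)$ and equals $\{x\}$.
Conversely, let the impression of $R$ contain $x$. Then rays with arguments
arbitrarily close to that of $R$ meet $V(B)$ and hence lie in it. Thus
$\ol R\cap K\subset Y(B)$ for all $B$, and $R$ lands at $x$.
\end{proof}

\begin{lem}\label{l:join}
Any two points of $K\cap W$ lie in a continuum $C\subset K\sm\{x\}$.
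\end{lem}

\begin{proof}
Let $z\in K\sm\{x\}$. By Theorem \ref{t:fiber}, there is a barrier $B$ with
$z\notin Y(B)$. Then $K\sm V(B)$ is a compact neighborhood of $z$ in $K$ that
misses $x$. By Theorem \ref{t:bb}, each of its components meets $B\cap K$, and
therefore contains a component of $B\cap K$. So there are finitely many of them, and
the one containing $z$ is a neighborhood of $z$ in $K$. Hence lying in a common
continuum in $K\sm\{x\}$ is an equivalence relation with open classes. By Theorem
\ref{t:rays}, the set $K\cap W$ lies in one class.
\end{proof}

\begin{lem}\label{l:encl}
Let $F_1,F_2\subset(K\cap W)\cup\{x\}$ be non-degenerate continua with
$F_1\cap F_2=\{x\}$. Then there is a Fatou component $U\subset W$ whose closure
contains $x$ and meets both $F_1\sm\{x\}$ and $F_2\sm\{x\}$.
\end{lem}

\begin{proof}
By Lemma \ref{l:join}, some continuum $C\subset K\sm\{x\}$ meets $F_1$ and $F_2$.
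Set $Z=F_1\cup F_2\cup C$. For $0<\eps<\mathrm{dist}(x,C)$, put
$\xi(z)=\min(1,|z-x|/\eps)$. For $j=1,2$, define a continuous map $u_j:Z\to\uc$ as
$e^{2\pi i\xi}$ on $F_j$ and as $1$ elsewhere. Its homotopy class does not depend on
$\eps$. The product $u_1u_2=e^{2\pi i\xi}$ is null-homotopic, but $u_1$ is not.
Indeed, a continuous logarithm of $u_1$ would be constant on $F_2\cup C$ and would
differ from $2\pi i\xi$ by a constant on $F_1$. This is impossible, since $\xi(x)=0$
and $\xi=1$ on $F_1\cap C$.

By Theorem \ref{t:be}, $u_1$ is homotopic to a product $\prod(z-a_j)^{n_j}$ with
$n_1\ne0$. Let $O$ be the component of $\C\sm Z$ containing $a_1$. By the same
theorem, this product is not null-homotopic on $\bd(O)$. So neither $u_1$ nor $u_2$
is constant on $\bd(O)$, for any $\eps$. Thus $\bd(O)$ meets both sets
$F_j\sm\{x\}$ arbitrarily close to $x$. Since $K$ is full, $O$ lies in a Fatou
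component $U$. As $\ol U$ meets $W$, we have $U\subset W$.
\end{proof}

\begin{lem}\label{l:fatou}
At most one Fatou component $U\subset W$ has $x$ on its boundary. It is a Jordan
domain, and $F\cap\bd(U)$ is connected for every continuum $F\subset J$.
\end{lem}

\begin{proof}
By Theorem B, such a component never maps to a Siegel disk, so Theorem \ref{t:ry}
applies to it. If there were two of them, we could apply Lemma \ref{l:encl} to arcs
that land at $x$ inside each, and one Fatou component would meet both. If
$F\cap\bd(U)$ were disconnected, then two regular (pre)periodic points of
$\bd(U)\sm F$ would separate it in $\bd(U)$. The corresponding cut through $U$ would
separate $F$ without meeting it.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) Let $E_1,E_2$ be distinct components of $Q\cap W$. By Theorem \ref{t:bb}, the
sets $F_j=E_j\cup\{x\}$ are continua. Let $U$ be given by Lemma \ref{l:encl}. By
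Lemma \ref{l:fatou}, the sets $F_j\cap\bd(U)$ are non-degenerate continua. They meet
only at $x$, so they are arcs that end at $x$ from the two sides. Since $U$ is unique,
a third component of $Q\cap W$ would also give such an arc, which is impossible. So
there are exactly two components, and $W$ is exceptional.

Conversely, let $W$ be exceptional. Take a cut through $U$ that passes through $x$
and a point of $\bd(U)\sm Q$. It meets $Q$ only at $x$ and separates the two halves
of the arc $Q\cap\bd(U)$. Hence $Q\cap W$ is disconnected.

(2) Suppose that a $Q$-ray $T$ lands at $x$ and is not isotopic to any $K$-ray landing
at $x$. Under the Riemann map for the complement of $\thu(Q)$, these $K$-rays become
disjoint curves from infinity to $\uc$, and $T$ lands at a different point of $\uc$.
Hence a terminal part of $T$ extends to a simple curve $T'$ from infinity that misses
$\thu(Q)$ and lies in one wedge $W$. The curve $T'$ cuts $W$ into two Jordan domains of
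the sphere. Each of them meets $Q$, as otherwise $T'$ could be moved across it to a
$K$-ray. By (1), $W$ is exceptional, and $T'$ separates the two components of $Q\cap W$
in $W$.

Near $x$, the curve $\bd(U)$ lies in $Q$. So a terminal part of $T'$ lies either in $U$
or outside $\ol U$. In the second case, a small crosscut of $U$ around $x$ would join the
two components of $Q\cap W$ in $W\sm T'$, a contradiction.

(3) The inequalities follow from (1) and Lemma \ref{l:fatou}. To attain $m+s$, take a
short arc around $x$ in the boundary of each of the $s$ Fatou components, and a component
of $J\cap W_i$ in each of the other $m-s$ wedges. Let $Q$ be the union of these sets and
$\{x\}$.

(4) Suppose that $W$ is exceptional. Let $f$ be an iterate of $P$ that fixes $x$ and the
$K$-rays landing at it. Then $f$ maps points of $W$ near $x$ to $W$, so $f(U)=U$ by Lemma
\ref{l:fatou}. Some iterated $f$-image of the arc $Q\cap\bd(U)$ is all of $\bd(U)$. Hence
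$Q$ is not invariant.
\end{proof}

\begin{rem}\label{r:disc}
Let $P$ have a disconnected filled Julia set. The component $K_0$ of this set containing
a periodic point is either a single repelling point or the connected filled Julia set of
a polynomial-like restriction of the return map (to a component of a sublevel set of the
Green function). By the Straightening Theorem \cite{dh85}, Theorem B therefore holds for
all polynomials of degree at least two. So does part (3) of the Main Theorem for a
regular periodic point $x$ with $K_0\ne\{x\}$, if $m$ denotes the number of components of
$K_0\sm\{x\}$.
\end{rem}

\begin{rem}
The Main Theorem does not extend to all points of $J$, even for invariant continua. Let
$P$ be quadratic with a Cremer fixed point. Its critical point $c$ is a cutpoint of the
invariant continuum $M\cup M^*\subset J$, since $M\cap M^*=\{c\}$. However, $P$ has small
cycles \cite{yoc95}, so no $K$-ray lands at $c$ \cite{kiw00}.
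\end{rem}

\end{document}
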